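\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{construction}{Construction}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\TT}{\mathbb T}
\newcommand{\sS}{\mathsf S}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\bp}{\mathbf p}
\newcommand{\bP}{\mathbf P}
\newcommand{\by}{\mathbf y}
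\newcommand{\bd}{\mathbf d}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arm}{arm}
\DeclareMathOperator{\leg}{leg}

\begin{document}

\title{Coloured integer partitions and elliptic algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a$ be coprime to $s$, and give the cell in column $x$ and row $y$ of a
Ferrers diagram the colour $x+ay$ modulo $s$. For $a=-1$, cores and quotients
yield the generating function of partitions by the number of cells of each
colour. We find a structure that persists for all $a$. When refined by an
arm--leg statistic, these generating functions satisfy the defining relations
of the Feigin--Odesskii elliptic algebra $\cQ_{s,k}$, where $ak\equiv1$ modulo
$s$, and no other relations. The refined series record the Betti numbers of
all components of the equivariant Hilbert schemes of a cyclic quotient surface
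singularity.

A sign-reversing involution then produces central elements. It gives a family
of partition identities that extends a cubic identity of the Borweins, and it
determines the centre of $\cQ_{s,k}$ for very general parameters.
\end{abstract}

\maketitle

\section{Introduction}

A classical way to refine the enumeration of partitions is to colour the cells
of the Ferrers diagram periodically and to record how often each colour
occurs. The outcome is well understood for only a few patterns. If the colours
are constant along diagonals, then cores and quotients give a theta function
divided by a power of Euler's product~\cite{GKS}. For the $2\times2$ pattern
there is Boulet's product formula~\cite{Boulet}.

If the colours are constant along columns, then one is counting remainders of
parts. Here Albion, Eisenk\"olbl, Fischer, Gangl, H\"ongesberg, Krattenthaler
and Rubey~\cite{AEFGHKR} found explicit formulas which also track the number
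$c_s$ of cells with leg length $0$ and arm length $-1$ modulo $s$. They observe
that $c_s$ is one of the statistics used by Buryak, Feigin and
Nakajima~\cite{BFN} to compute Betti numbers of Hilbert schemes. Bijective
treatments of such statistics are due to Loehr and Warrington~\cite{LW} and to
Vidalis~\cite{Vidalis}.

Geometry asks for the other linear colourings as well. The partitions with
prescribed numbers of cells of each colour index the cells of one component of
an equivariant Hilbert scheme. Gusein-Zade, Luengo and
Melle-Hern\'andez~\cite{GLM} computed many terms of the generating function of
the components in which all colours are equally frequent, and saw no formula.
Bejleri and Zaimi~\cite{BZ} proved a periodicity theorem for these components.
They posed the problem of understanding the generating function, and suggested
that it is quasimodular. See \cite{BG,Gao} for recent work on these spaces.

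The aim of this paper is to show that an elliptic curve does govern these
numbers, provided that all components are taken together. Their generating
functions, written in suitable non-commuting variables, generate the elliptic
algebra of Feigin and Odesskii~\cite{OF}. Every one of these algebras arises in
this way. We do not obtain a closed formula for a single component, and we
neither prove nor refute the quasimodularity suggested in~\cite{BZ}. In our
results the theta functions appear in the equations between the series.

Section~\ref{sec:2} contains the definitions and statements.
Theorem~\ref{main} is the identification with the elliptic algebra.
Theorem~\ref{central} expresses certain central series as polynomials in our
generating functions, and Corollary~\ref{centre} deduces the centre of the
elliptic algebra. The proofs proceed by the number of partitions involved.
Section~\ref{sec:3} treats one partition. Section~\ref{sec:4} treats two, by
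interleaving their rows, and proves Theorem~\ref{main}. Arbitrary families are
considered in Section~\ref{sec:5}, and the involution proving
Theorem~\ref{central} is given in Section~\ref{sec:6}.

\section{Definitions and Results}\label{sec:2}

We fix integers $s\ge2$, $a$ and $k$ with $ak\equiv1\pmod s$. We write $[d]$ for
the remainder of $d$ in $\{0,\dots,s-1\}$, and we put $\epsilon(d)=1$ if
$[d]=0$ and $\epsilon(d)=0$ otherwise. Let $q$ and $v$ be indeterminates, and
set
\[
Q=q^s,\qquad t=v^s,\qquad \FF=\mathbb Q(v^{1/2}),\qquad \KK=\FF((q)).
\]
As usual, $(z;p)_\infty=\prod_{i\ge0}(1-zp^i)$.

In a lattice point $(x,y)$, the coordinate $x$ increases to the right and $y$
increases downwards. The \emph{colour} of $(x,y)$ is $x+ay\in\Z/s$. We draw
Ferrers diagrams in the English convention, and a cell has the colour of its
upper left vertex. The upper left vertex of the whole diagram may be any
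lattice point, called its \emph{origin}.

The \emph{boundary path} of a partition $\lambda$ consists of north steps
$(0,-1)$ and east steps $(1,0)$. It arrives from infinitely far below along the
vertical line through the origin, follows the lower right border of $\lambda$,
and leaves to the right along the horizontal line through the origin. Let
$g_0,h_1,g_1,\dots,h_m,g_m$ be the colours of its turning points, in order.

Let $\TT$ be the $\FF$-algebra with invertible generators $u_g$, $g\in\Z/s$,
subject to
\begin{equation}\label{torus}
u_gu_h=v^{[k(h-g)]-[g-h]}\,u_hu_g .
\end{equation}
The \emph{word} of $\lambda$ is $u_{g_0}u_{h_1}^{-1}u_{g_1}\cdots
u_{h_m}^{-1}u_{g_m}$. Our objects of study are the series
\begin{equation}\label{Z}
Z_g=\sum_\lambda q^{|\lambda|}\,u_{g_0}u_{h_1}^{-1}u_{g_1}\cdots
u_{h_m}^{-1}u_{g_m}\ \in\ \TT[[q]],
\end{equation}
where the sum is over all partitions, placed at an origin of colour $g$.

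For $v=1$ the variables commute, and adding a cell of colour $i$ multiplies the
summand by $q_i=q\,u_{i+1}u_{i+a}/(u_iu_{i+a+1})$. The monomials $q_i$ are
algebraically independent. Hence $Z_g/u_g$ is then the generating function of
partitions by the number of cells of each colour. For general $v$, reordering
the words brings out the statistic
\[
\inv(\lambda)=\#\{z\in\lambda:\ \arm(z)+1\equiv a\leg(z)\pmod s\},
\]
see Lemma~\ref{word}. Among the cells counted here, those of leg length zero
are the $c_s(\lambda)$ cells of~\cite{AEFGHKR}.

Put $\theta(z)=(z;Q^s)_\infty(Q^s/z;Q^s)_\infty$ and
\[
\varkappa(m,n)=v^{m-n}q^{mn}\,
\frac{\theta(Q^{m+n})}{\theta(t^{-1}Q^m)\,\theta(tQ^n)} .
\]
Since $\theta(Q^sz)=\theta(1/z)=-z^{-1}\theta(z)$, this depends only on $m$ and
$n$ modulo $s$, and $\varkappa(-m,-n)=-\varkappa(n,m)$. The \emph{elliptic
algebra} $\cQ_{s,k}$ has generators $T_i$, $i\in\Z/s$, and relations
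\begin{equation}\label{FO}
\sum_{r\in\Z/s}\varkappa(j-i-r,\,kr)\,T_{j-r}T_{i+r}=0,\qquad i,j\in\Z/s .
\end{equation}
This is the definition of \cite{OF,Odesskii,CKS} in multiplicative notation,
for the elliptic curve $\mathbb C^*/Q^{\Z}$ and its point $v$. Unless stated
otherwise, we work over $\KK$.

\begin{theorem}\label{main}
The series $Z_g$ satisfy the relations \eqref{FO}. Moreover, $T_g\mapsto Z_g$
is an isomorphism from $\cQ_{s,k}$ onto the $\KK$-algebra generated by the
$Z_g$.
\end{theorem}

\begin{example}
Let $s=3$ and $a=k=1$. Then $u_{g+1}u_g=vu_gu_{g+1}$ and
\[
Z_0=u_0+q\,u_1u_2^{-1}u_1+q^2(u_1u_0^{-1}u_2+u_2u_0^{-1}u_1)
+q^3(2u_0+u_2u_0^{-1}u_2u_0^{-1}u_2)+\cdots .
\]
Shifting the indices gives $Z_1$ and $Z_2$. We obtain the relation
\[
\theta(tQ)\,Z_1Z_0-v\,\theta(Q/t)\,Z_0Z_1=qv^{-1}\theta(t)\,Z_2^2
\]
and its two shifts, which define the three-dimensional Sklyanin algebra. The
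coefficient of $q$ on both sides is $(v^{-1}-v^2)u_2^2$.
\end{example}

For our second result, let
\[
c=\gcd(s,k+1)=\gcd(s,a+1),\qquad \ell=s/c .
\]
For $b\in\Z/c$, let $C_b$ be the product, in any fixed order, of the $\ell$
variables $u_g$ with $g\equiv b\pmod c$. These products are central in $\TT$,
see Lemma~\ref{centralmon}. Let $\mathcal Y$ be the set of integer vectors
$\by=(y_1,\dots,y_\ell)$ with sum $1+\dots+\ell$ whose entries are distinct
modulo $\ell$. We write $\sgn(\by)$ for the sign of the permutation $j\mapsto
y_j$ of $\Z/\ell$.

\begin{theorem}\label{central}
For each $b\in\Z/c$ there is a series $\Omega_b=C_b+O(q)$ that is a
homogeneous polynomial of degree $\ell$ in the $Z_g$ over $\FF[[q]]$, and whose
coefficients are Laurent polynomials in $C_0,\dots,C_{c-1}$. If $c=1$, then one
may take $\Omega_0=C_0/(Q;Q)_\infty$.

For $v=1$ and every integer $b$, we have explicitly
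\begin{equation}\label{det}
\sum_{\by\in\mathcal Y}\sgn(\by)\,q^{\frac12\sum_j(y_j-j)^2}
\prod_{j=1}^{\ell}Z_{b+j+ay_j}
=Z_b\big|_{q\to q^\ell,\ u_g\to C_g}.
\end{equation}
\end{theorem}

On the right of \eqref{det}, colours matter only modulo $c$, where they are
constant along diagonals. This side is therefore given by $c$-cores and
$c$-quotients.

\begin{corollary}\label{centre}
The centre of $\cQ_{s,k}$ is a polynomial ring in $c$ generators of degree
$s/c$. The same is true over $\mathbb C$ for all $(q,v)$ with $0<|q|<1$ and
$v\neq0$ outside a countable union of proper analytic subsets.
\end{corollary}

This description of the centre was put forward by Feigin and Odesskii,
see~\cite{Odesskii}. We know of no published proof for general $k$.

\begin{example}
For $s=3$, $a=1$ and $v=1$, collecting terms in \eqref{det} with the help of
the product formulas in~\cite{BBG} gives
\[
\Bigl(\sum_{m,n\in\Z}Q^{m^2+mn+n^2}\Bigr)Z_0Z_1Z_2
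-q\,\frac{(Q^3;Q^3)_\infty^3}{(Q;Q)_\infty}\,(Z_0^3+Z_1^3+Z_2^3)
=\frac{u_0u_1u_2}{(Q;Q)_\infty}.
\]
Setting all $u_g=1$ turns each $Z_g$ into $1/(q;q)_\infty$. What remains is the
Borweins' identity $a(q^3)-c(q^3)=(q;q)_\infty^3/(q^3;q^3)_\infty$, in the
notation of~\cite{BBG}.
\end{example}

\begin{remark}\label{geometry}
Let $\Z/s$ act on $\mathbb C^2$ with weights $(1,a)$. For
$\bd=(d_0,\dots,d_{s-1})$, let $H_\bd$ be the scheme of invariant ideals whose
quotient contains the $i$-th character $d_i$ times. It has a decomposition into
affine cells, indexed by the partitions with origin $(0,0)$ and $d_i$ cells of
colour $i$. The cell of $\lambda$ has dimension $\inv(\lambda)+c_s(\lambda')$,
where $\lambda'$ is the conjugate partition. This is \cite[Sec.~3]{BZ}; it is
written there for $d_0=\dots=d_{s-1}$, but the proof does not use this
assumption. We show in Section~\ref{sec:3} that
\begin{equation}\label{betti}
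\frac{(Q;Q)_\infty}{(tQ;Q)_\infty}\,Z_0
=\sum_\bd (q/v)^{d_0+\dots+d_{s-1}}
\Bigl(\sum_i\dim H^{2i}_c(H_\bd,\mathbb Q)\,t^i\Bigr)\,\mathfrak m_\bd ,
\end{equation}
where $\mathfrak m_\bd\in\TT$ is an explicit monomial. The relations \eqref{FO}
are homogeneous, so they also hold for the series \eqref{betti} and its shifts.
Thus Theorem~\ref{main} is a system of quadratic equations for the Betti
numbers of all the spaces $H_\bd$.
\end{remark}

\begin{remark}
Several ingredients come from earlier work. The sum \eqref{Z} has the shape of
a $t$-analogue of a $q$-character \cite{Nakajima}, or of Nekrasov's
$qq$-character \cite{Nekrasov}, with positions reduced modulo $s$. Reading
arm--leg statistics as inversions between steps that leave the same vertex is
the method of~\cite{LW,Vidalis}.

That elliptic $R$-matrices are infinite products of trigonometric ones goes
back to \cite{RF,Fronsdal,JKOS}, and their expression by Kronecker's function
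appears in~\cite{Polishchuk}. Lemma~\ref{elliptic} is a version of these facts,
which we prove in the form we need. The path switching in Section~\ref{sec:5}
is that of the quantum Lindstr\"om lemma~\cite{Casteels}. The involution in
Section~\ref{sec:6} is a weighted variant of the one of Gessel and
Krattenthaler~\cite{GK}.
\end{remark}

\section{The case of one partition}\label{sec:3}

In this section we put words into a normal form, which explains the statistic
$\inv$. We then record a recursion that builds a partition row by row.

\subsection{A normal form for words}
Let $\rho(d)=[kd]/s-(s-1)/(2s)$. Its sum over a period is zero. Hence there is
a unique $s$-periodic function $\sigma$ with $\sigma(0)=0$ and
$\sigma(d)-\sigma(d-1)=\rho(d)$. We have
\begin{equation}\label{sigma}
\rho(d-a)-\rho(d)=\epsilon(d)-\frac1s,\qquad
\sigma(d)-\sigma(-d)=\frac{[kd]-[-d]}s .
\end{equation}
For the second formula, let $0<d<s$. Its left side is
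$\sum_{j=1-d}^d\rho(j)$, and $\rho(j)+\rho(-j)=1/s$ for $0<j<s$.

Take commuting invertible variables $X_g$ and commuting invertible variables
$Y_g$ with $X_gY_h=t^{\sigma(h-g)}Y_hX_g$. By \eqref{sigma}, we may identify
$u_g$ with $Y_gX_g$. For $D\in\Z^{\Z/s}$ put $\langle
D\rangle=\prod_gY_g^{D_g}\prod_gX_g^{D_g}$. These elements form a basis of
$\TT$, and
\begin{equation}\label{mult}
\langle D\rangle\langle D'\rangle=t^{\sigma(D,D')}\langle D+D'\rangle,
\qquad\text{where }\ \sigma(D,D')=\sum_{g,h}D_gD'_h\,\sigma(h-g).
\end{equation}

For a boundary path $P$ and a lattice point $\bp$, let $D_P(\bp)$ be the number
of east steps leaving $\bp$ minus the number arriving at $\bp$. It is $1$ at the
turns from north to east, $-1$ at the other turns, and $0$ elsewhere. Summing
over the points of each colour gives a vector $\overline D_P\in\Z^{\Z/s}$.

\begin{lemma}\label{word}
The word of a partition $\lambda$ with boundary path $P$ equals
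$v^{-|\lambda|}t^{\inv(\lambda)}\langle\overline D_P\rangle$.
\end{lemma}

\begin{proof}
The word is $Y_{g_0}(X_{g_0}X_{h_1}^{-1})(Y_{h_1}^{-1}Y_{g_1})\cdots X_{g_m}$.
By telescoping, the part between the two outer factors is a product over the
steps of $P$ from the first turn to the last. An east step leaving a point of
colour $g$ contributes $X_gX_{g+1}^{-1}$, and a north step leaving a point of
colour $h$ contributes $Y_h^{-1}Y_{h-a}$. By \eqref{sigma}, moving the second
of these to the left of the first produces the factor $t^{\epsilon(h-g)}v^{-1}$.

The pairs consisting of an east step and a later north step correspond to the
cells $z$ of $\lambda$. The starting points of the two steps differ by
$(\arm(z)+1,-\leg(z))$. They have the same colour exactly when $z$ is counted
by $\inv(\lambda)$.
\end{proof}

\begin{proof}[Proof of \eqref{betti}]
Inserting $s$ parts equal to $n$ into $\lambda$ does not change its word. It
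multiplies $q^{|\lambda|}$ by $Q^n$ and increases $c_s(\lambda')$ by one. Every
partition arises by a unique multiset of such insertions from a unique
partition with $c_s(\lambda')=0$. Hence the extra weight $t^{c_s(\lambda')}$
multiplies \eqref{Z} by $(Q;Q)_\infty/(tQ;Q)_\infty$. Now apply
Lemma~\ref{word}. The vector $\overline D_P$ depends only on $\bd$, and
$\mathfrak m_\bd=\langle\overline D_P\rangle$.
\end{proof}

\begin{lemma}\label{centralmon}
The monomial $\langle D\rangle$ is central in $\TT$ if and only if $D_g$
depends only on $g$ modulo $c$.
\end{lemma}

\begin{proof}
Centrality means that the convolution of $D$ with $\phi(d)=[kd]-[-d]$ is zero.
We have $\sum_d\phi(d)=0$. For an $s$-th root of unity $\zeta\ne1$,
\[
\sum_d\phi(d)\zeta^d=\frac s{\zeta^a-1}-\frac s{\zeta^{-1}-1},
\]
which vanishes if and only if $\zeta^c=1$. So the condition is that the Fourier
transform of $D$ is supported on the $c$-th roots of unity.
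\end{proof}

\subsection{Adding a row}
For a function $F$ on $\Z/s$ with values in $\TT[[q]]$, define
\[
(M(w)F)(i)=\sum_{m\ge0}w^m\,u_iu_{i+m}^{-1}\,F(i+m-a).
\]
Put $\Psi_0(i)=u_i$ and $\Psi_h=M(q^h)\Psi_{h-1}$. Then $\Psi_h(g+ah)$ is the
part of the sum \eqref{Z} over the partitions with at most $h$ parts. This
follows by induction on $h$: the index $m$ is the length of row $h$, and we
remove the first $m$ columns. In particular,
\begin{equation}\label{Psi}
\Psi_h(g+ah)\equiv Z_g\pmod{q^{h+1}}.
\end{equation}

\section{The case of two partitions}\label{sec:4}

In the product $Z_iZ_j$, one partition is built completely before the other.
We shall compare this with building both at once, row by row. Changing the
delay between the two partitions by one row costs an explicit matrix, and the
product of all these matrices is elliptic.

\subsection{The basic operation: exchanging two rows}
We use the following operators on functions $F(i,j)$ of two colours. The
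operators $\sS_1$ and $\sS_2$ increase the first and the second argument by
one, and $\sP$ interchanges the arguments. We put $\sN_1=\sS_1^{-a}$,
$\sN_2=\sS_2^{-a}$ and $\sN=\sN_1\sN_2$. The operators $U_1$ and $U_2$ multiply
from the left by $u_i$ and $u_j$.

Throughout this section $d=i-j$, and a function of $d$ acts by multiplication.
We abbreviate
\[
\epsilon=\epsilon(d),\quad \Gamma=v^{[kd]},\quad \overline\Gamma=v^{[-kd]},\quad
\Theta=v^{[-d]},\quad \overline\Theta=v^{[d]}.
\]
Then \eqref{torus} and the equation $[kd-1]+[-kd]=s-1$ give
\begin{equation}\label{UU}
\Gamma U_1U_2=\Theta U_2U_1,\qquad
\overline\Gamma U_2U_1=\overline\Theta U_1U_2,\qquad
\sN_1\Gamma=v^{s-1}\,\overline\Gamma^{-1}\sN_1 .
\end{equation}
Define
\begin{align*}
A(w)&=U_1(1-w\sS_1)^{-1}U_1^{-1}\sN_1,\\
B(w)&=\Gamma^{-1}U_2(1-w\sS_2)^{-1}U_2^{-1}\Gamma\,\sN_2 .
\end{align*}
Thus $A(w)$ is $M(w)$ acting on the first argument, and $B(w)$ is a twisted
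version of $M(w)$ acting on the second. For a function $F$ of one colour, let
$(\sE F)(i,j)=u_iF(j)$.

Finally, put $e_z(d)=z^{[d]}/(1-z^s)$ and $e_z^+(d)=e_z(d)-\epsilon(d)$, and let
\begin{gather*}
R(z)=1-\frac{1-t}t\,\overline\Gamma\,e_z^+(d)\,\sP,\qquad
\widetilde R(z)=1+(1-t)\,\Gamma^{-1}e_z^+(d)\,\sP,\\
\gamma(z)=\frac{(1-tz^s)(1-z^s/t)}{(1-z^s)^2}.
\end{gather*}
Both operators have scalar entries, commute with $\sN$, and are $1+O(z)$. For
$d\ne0$ they have the form $1\mp f(d)\sP$ with
$f(d)f(-d)=(1-t)^2z^s/(t(1-z^s)^2)$. For $d=0$ they are the scalars
$(1-t^{\mp1}z^s)/(1-z^s)$. Hence
\begin{equation}\label{unitary}
R(z)\widetilde R(z)=\widetilde R(z)R(z)=\gamma(z).
\end{equation}

\begin{lemma}\label{exchange}
We have
\begin{align}
R(w'/w)\,B(w')A(w)&=A(w)B(w')\,R(w'/w),\label{RLL}\\
R(z)\,B(z)\,\sE&=\gamma(z)\,\sE\,M(vz).\label{exit}
\end{align}
\end{lemma}

\begin{proof}
Put $z=w'/w$, $V=U_1U_2$, $\Sigma_1=(1-w\sS_1)^{-1}$,
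$\Sigma_2=(1-w'\sS_2)^{-1}$, and
\[
\cR=e_v(d)-e_z(d)\sP .
\]
The operator $U_1$ commutes with $\Sigma_2$, and $U_2$ commutes with
$\Sigma_1$. Using \eqref{UU}, we obtain
\begin{gather*}
B(w')A(w)=V\Theta^{-1}\Sigma_2\Theta\Sigma_1V^{-1}\sN,\qquad
A(w)B(w')=V\Sigma_1\overline\Theta\Sigma_2\overline\Theta^{-1}V^{-1}\sN,\\
V\cR\Theta V^{-1}=\Theta e_v(d)-\overline\Gamma e_z(d)\sP=\frac t{1-t}R(z).
\end{gather*}
So \eqref{RLL} is equivalent to $\overline\cL\cR=\cR\cL$, where
\begin{align*}
\cL&=(\Sigma_2\Theta\Sigma_1\Theta^{-1})^{-1}
=(1-wvt^{-\epsilon}\sS_1)(1-w'\sS_2),\\
\overline\cL&=(\Sigma_1\overline\Theta\Sigma_2\overline\Theta^{-1})^{-1}
=(1-w'vt^{-\epsilon}\sS_2)(1-w\sS_1).
\end{align*}
These two operators have the same constant term and the same term in
$\sS_1\sS_2$, and both terms commute with $\cR$. It remains to show that $\cR$
is annihilated by the linear map
\[
O\longmapsto(\sS_1+zvt^{-\epsilon}\sS_2)\,O-O\,(vt^{-\epsilon}\sS_1+z\sS_2).
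\]
We use $e_z(d+1)=ze_z(d)+\epsilon(d+1)$ and $vt^{-\epsilon}e_v(d-1)=e_v(d)$. The
image of $e_v(d)$ is
\[
\bigl(e_v(d+1)-vt^{-\epsilon}e_v(d)\bigr)\sS_1
=\sS_1\epsilon-vt^{-1}\epsilon\,\sS_1 .
\]
The image of $e_z(d)\sP$ is $\sS_1\epsilon\,\sP-vt^{-1}\epsilon\,\sS_2\sP$. The
two images agree, since $\sS_2\sP=\sP\sS_1$ and $\epsilon\sP=\epsilon$. This
proves \eqref{RLL}.

For \eqref{exit} take $w'=z$, and put $f(j)=u_j^{-1}F(j-a)$. Then
\[
B(z)\sE F=V\Theta^{-1}\Sigma_2\Theta f,\qquad
\sE M(vz)F=V(1-vz\sS_2)^{-1}f .
\]
We must therefore show that
$\frac{1-t}t\cR\Sigma_2\Theta f=\gamma(z)(1-vz\sS_2)^{-1}f$. By linearity and
translation invariance we may take $f(j)=\epsilon(j)$. In this case
$\Sigma_2\Theta f=v^{[-i]}e_z(-j)$. Write $[i-j]+[-i]=[-j]+\eta s$ with
$\eta\in\{0,1\}$. For both values of $\eta$,
\[
\cR\Sigma_2\Theta f
=v^{[-j]}e_z(-j)\Bigl(\frac{t^\eta}{1-t}-\frac{z^{s\eta}}{1-z^s}\Bigr)
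=\frac t{1-t}\,\gamma(z)\,e_{vz}(-j).
\]
Since $(1-vz\sS_2)^{-1}f=e_{vz}(-j)$, the proof is complete.
\end{proof}

\subsection{Interleaving the rows}

\begin{construction}[\sc Interleaving with delay $n$]
For $n,h\ge0$ let
\[
W_{n,h}=A(q^h)B(q^{h+n}/v)\cdots A(q^2)B(q^{2+n}/v)\,A(q)B(q^{1+n}/v)\,\sE\Psi_n,
\]
and define $W_n(i,j)=\lim_{h\to\infty}W_{n,h}\bigl(i+ah,\,j+a(h+n)\bigr)$.
\end{construction}

The limit exists $q$-adically, because $A(w)\equiv\sN_1$ and $B(w)\equiv\sN_2$
modulo $w$. For an operator $O$ write $O^{(n)}=\sN_2^{-n}O\,\sN_2^n$, and put
\[
\cF(z)=\cdots R(q^2z)^{(2)}R(qz)^{(1)},\qquad
\widetilde\cF(z)=\widetilde R(qz)^{(1)}\widetilde R(q^2z)^{(2)}\cdots .
\]
By \eqref{unitary}, their product in either order is the scalar
$\prod_{n\ge1}\gamma(q^nz)$.

\begin{lemma}\label{annihilate}
The function $(i,j)\mapsto Z_iZ_j$ is annihilated by
$\widetilde R(1/v)\,\widetilde\cF(1/v)$.
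\end{lemma}

\begin{proof}
Let $n\ge1$. The product $B(q^{h+n}/v)W_{n-1,h}$ consists of the $h$ pairs
$B(q^{m+n}/v)A(q^m)$, $m=h,\dots,1$, followed by $B(q^n/v)\sE\Psi_{n-1}$. We
move $R(q^n/v)$ through the pairs by \eqref{RLL} and then apply \eqref{exit}.
This gives
\[
R(q^n/v)\,B(q^{h+n}/v)\,W_{n-1,h}=\gamma(q^n/v)\,W_{n,h}.
\]
Letting $h\to\infty$, we get $R(q^n/v)^{(n)}W_{n-1}=\gamma(q^n/v)W_n$. The
scalar is a unit in $\FF[[q]]$, so
\[
W_{n-1}=\widetilde R(q^n/v)^{(n)}W_n .
\]
Modulo $q^{n+1}$, every operator $B$ in $W_{n,h}$ equals $\sN_2$. By \eqref{Psi}
it follows that $W_n(i,j)\equiv Z_iZ_j$ modulo $q^{n+1}$. Hence
$\widetilde\cF(1/v)$ maps $Z_iZ_j$ to $W_0$.

It remains to show that $\widetilde R(1/v)W_0=0$. By \eqref{torus}, the operator
$R(1/v)$ multiplies the function $\sE\Psi_0=u_iu_j$ by $2$ where $d\neq0$ and by
$1+1/t$ where $d=0$. So $\sE\Psi_0$ lies in the image of $R(1/v)$. By
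\eqref{RLL}, this image is stable under each operator $A(q^m)B(q^m/v)$, so it
contains $W_{0,h}$. As $\gamma(1/v)=0$, equation \eqref{unitary} gives
$\widetilde R(1/v)W_{0,h}=0$. Now let $h\to\infty$.
\end{proof}

\subsection{Evaluating the infinite product}
Here we let $q$ and $v$ be complex numbers with $0<|q|<|v|<1$. The series
\[
\cK(z)=\sum_{n\in\Z}v^n\bigl(e_{q^nz}(d)\,\sP\bigr)^{(n)}
\]
then converges to a meromorphic matrix function on $\mathbb C^*$, and so do the
products $\cF(z)$ and $\widetilde\cF(z)$.

\begin{lemma}\label{elliptic}
We have
\[
\sP\cF(1/z)\sP\;\Gamma\,\widetilde R(z)\,\widetilde\cF(z)
=(1-t)\Bigl(\prod_{n\ge1}\gamma(q^n)\Bigr)\,\cK(z).
\]
\end{lemma}

\begin{proof}
Denote the left side by $\cG(z)$, and put $\widehat R(z)=\sP R(1/z)\sP$. Since
$\widehat R$ commutes with $\sN$,
\[
\cG(z)=\cdots\widehat R(q^{-2}z)^{(-2)}\widehat R(q^{-1}z)^{(-1)}\;\Gamma\,
\widetilde R(z)\,\widetilde R(qz)^{(1)}\widetilde R(q^2z)^{(2)}\cdots .
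\]
We have $\Gamma^{(1)}=v^{s-1}\overline\Gamma^{-1}$,
$\Gamma\overline\Gamma=t^{1-\epsilon}$ and
$e_z^+(d)=-e^+_{1/z}(-d)-\epsilon$. These give
\begin{equation}\label{hat}
\widehat R(z)=t^{-1}\Gamma\widetilde R(z)\overline\Gamma,
\qquad\text{that is,}\qquad
\widehat R(z)\,\Gamma^{(1)}=v^{-1}\Gamma\widetilde R(z).
\end{equation}
Consequently $\cG(qz)^{(1)}=v^{-1}\cG(z)$. Shifting the summation index shows
that $\cK$ satisfies the same equation.

Both functions have at most simple poles, located where $z^s\in Q^\Z$. Near
$z=1$, the polar part of $\cK$ is that of $\sP/(1-z^s)$, and the polar part of
$\cG$ is that of
\[
\sP\cF(1)\sP\;\frac{(1-t)\sP}{1-z^s}\;\widetilde\cF(1)
=(1-t)\Bigl(\prod_{n\ge1}\gamma(q^n)\Bigr)\frac{\sP}{1-z^s}.
\]
So the difference $\Delta(z)$ of the two sides of the lemma is regular at
$z=1$.

Let $\zeta^s=1$. Conjugation by the multiplication operator $\zeta^i$ fixes
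$\sN_2$ and all functions of $d$, and it sends $e_z(d)\sP$ to
$e_{\zeta z}(d)\sP$. By \eqref{hat}, it therefore sends $\Delta(z)$ to
$\Delta(\zeta z)$. Together with the functional equation, this shows that
$\Delta$ is holomorphic on $\mathbb C^*$.

Finally, $\sN_2^s=1$ implies $\Delta(Qz)=t^{-1}\Delta(z)$. As $|Q|<|t|<1$, we
have $Q^m\ne t^{-1}$ for all $m\in\Z$. Hence every Laurent coefficient of
$\Delta$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Set $z=1/v$ in Lemma~\ref{elliptic} and expand both sides in powers of $q$. The
coefficients are rational functions of $v$, so the identity holds over
$\FF[[q]]$. By Lemma~\ref{annihilate}, the operator $\cK(1/v)$ annihilates
$Z_iZ_j$. By definition,
\[
(\cK(1/v)F)(i,j)=\sum_{n\in\Z}v^n\,e_{q^n/v}(i-j-an)\,F(j+an,\,i-an).
\]
Fix $n$ modulo $s$ and put $m=[i-j-an]$. We use Kronecker's formula, a special
case of Ramanujan's ${}_1\psi_1$ summation \cite[Sec.~5.2]{GR}:
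\[
\sum_{l\in\Z}\frac{x^l}{1-yQ^{sl}}
=(Q^s;Q^s)_\infty^2\,\frac{\theta(xy)}{\theta(x)\theta(y)},
\qquad |Q^s|<|x|<1 .
\]
With $x=tQ^m$ and $y=Q^n/t$, it shows that the coefficient of $F(j+an,i-an)$ is
\[
(Q^s;Q^s)_\infty^2\,\varkappa(n,m)=-(Q^s;Q^s)_\infty^2\,\varkappa(-m,-n).
\]
The substitution $r=-an$ now gives \eqref{FO} for the series $Z_g$.

For $0<m,n<s$ we have $\varkappa(m,n)=O(q)$, while $\varkappa(m,0)$ and
$\varkappa(0,n)$ are units of $\FF[[q]]$. Modulo $q$, the relation \eqref{FO}
with $i\ne j$ thus says that $T_jT_i$ is a non-zero multiple of $T_iT_j$. By
Nakayama's lemma, each graded piece of the algebra defined by \eqref{FO} over
$\FF[[q]]$ is spanned by the monomials $T_0^{n_0}\cdots T_{s-1}^{n_{s-1}}$.
Their images are congruent to $u_0^{n_0}\cdots u_{s-1}^{n_{s-1}}$ modulo $q$,
and are therefore linearly independent. This proves injectivity.
\end{proof}

Let $\cA_n$ be the $\FF[[q]]$-span of the products of $n$ of the series $Z_g$.
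We have just seen that $\cA_n$ has a finite basis that stays independent
modulo $q$. Hence $\cA_n$ is $q$-adically closed in $\TT[[q]]$, and
$\cA_n\cap q\TT[[q]]=q\cA_n$.

\section{The general case}\label{sec:5}

We now interleave any number $n$ of boundary paths, step by step. We no longer
need to know the resulting matrices explicitly.

Two properties of a boundary path $P$ with origin $(x_0,y_0)$ and partition
$\lambda$ will be used. Both follow by adding one cell at a time. First,
\begin{equation}\label{steps}
\sum_{x'\le x}D_P(x',y)\qquad\text{and}\qquad\sum_{y'<y}D_P(x,y')
\end{equation}
are the numbers of east steps and of north steps, respectively, that leave
$(x,y)$. Second, for arbitrary functions $f_1$ and $f_2$,
\begin{equation}\label{moments}
\sum_{x,y}D_P(x,y)\bigl(f_1(x)+f_2(y)+xy\bigr)
=f_1(x_0)+f_2(y_0)+x_0y_0-|\lambda| .
\end{equation}

\begin{construction}[\sc Interleaving by a schedule]
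A \emph{schedule} consists of real numbers $\beta>0$ and $\xi_1,\dots,\xi_n$
such that $\xi_i-\xi_j\notin\Z+\beta\Z$ for $i\neq j$. Put
$\tau(x,y)=x-\beta y$. In a family $\bP=(P_1,\dots,P_n)$ of boundary paths, the
step of $P_j$ leaving $\bp$ takes place at time $\tau(\bp)+\xi_j$.

Let $\inv(\bP)$ be the number of pairs consisting of an east step and a later
north step, of any paths of the family, that leave points of the same colour.
Let $|\bP|$ be the total size of the partitions, and let $\overline
D_\bP=\sum_j\overline D_{P_j}$. For given origins, define
\[
\Phi=\sum_\bP\tilde q^{\,|\bP|}\,t^{\inv(\bP)}\,\langle\overline D_\bP\rangle,
\qquad\text{where }\tilde q=qv^{-n}.
\]
\end{construction}

The number $\inv(\bP)$ is finite, since the times of the east steps tend to
$+\infty$ and those of the north steps tend to $-\infty$. Let $\Lambda$ be the
lattice of points of colour $0$.

\begin{lemma}\label{separated}
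Fix $\beta$, the origins, and $N\ge0$. If all differences $\xi_{j+1}-\xi_j$ are
large enough, then $\Phi$ is congruent modulo $q^N$ to a power of $v^{1/2}$
times $Z_{g_1}\cdots Z_{g_n}$. Here $g_j$ is the colour of the $j$-th origin.
\end{lemma}

\begin{proof}
Only finitely many families have $|\bP|<N$. Let $i<j$. For large differences,
no east step of $P_j$ precedes a north step of $P_i$. By \eqref{steps}, the
remaining pairs between these two paths contribute
\[
\sum_{\bp,\bp'}D_{P_i}(\bp)\,D_{P_j}(\bp')\,\nu(\bp'-\bp)
\]
to $\inv(\bP)$, where
\[
\nu(x,y)=\#\{(x',y')\in\Lambda:\ x'\le x,\ y'>y,\ \tau(x',y')>\xi_i-\xi_j\}.
\]
On any bounded rectangle, once $\xi_j-\xi_i$ is large,
\[
\nu(x,y)-\nu(x-1,y)-\nu(x,y+1)+\nu(x-1,y+1)=\epsilon(x+ay+a).
\]
By \eqref{sigma}, the function $\sigma(x+ay)-xy/s$ satisfies the same equation.
So on the rectangle it differs from $\nu$ by a function of the form
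$f_1(x)+f_2(y)$. By \eqref{moments}, the contribution is
\[
\sigma(\overline D_{P_i},\overline D_{P_j})+(|\lambda_i|+|\lambda_j|)/s
\]
plus a constant that does not depend on the partitions $\lambda_i,\lambda_j$ of
the two paths. Summing over $i<j$, we obtain the claim from \eqref{mult} and
Lemma~\ref{word}.
\end{proof}

\begin{lemma}\label{span}
For every schedule and all origins, $\Phi$ belongs to $\cA_n$.
\end{lemma}

\begin{proof}
For each family, $\inv(\bP)$ is unchanged by a sufficiently small perturbation
of the schedule. As $\cA_n$ is closed, we may fix an irrational $\beta$. We
prove by induction on $N$ that
\begin{equation}\label{claim}
\Phi\in\cA_n+q^N\TT[[q]]
\end{equation}
for all $\xi=(\xi_1,\dots,\xi_n)$ and all origins. The case $N=0$ is trivial.

Let $N\ge1$ and fix the origins. By Lemma~\ref{separated}, \eqref{claim} holds
for well separated $\xi$. Join such a point to the given $\xi$ by a segment
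that meets the hyperplanes $\xi_i-\xi_j\in\Z+\beta\Z$ one at a time. Modulo
$q^N$, the series $\Phi$ changes at only finitely many points of the segment.
At each of them we have $\xi_i-\xi_j\in\tau(\Lambda)$ for one pair $\{i,j\}$.

We examine such a point. Translating $P_j$ by a vector of $\Lambda$ and
adjusting $\xi_j$ changes nothing, so we may assume that $\xi_i=\xi_j$. Let
$\Phi^+$ be the limit of $\Phi$ from the side where $P_i$ is slightly earlier
than $P_j$, and let $\Phi^-$ be the other limit. Call a common point of $P_i$
and $P_j$ a \emph{split} if the two paths leave it in different directions.

Fix the other paths and the multiset of steps of $P_i$ and $P_j$ together. This
fixes $\overline D_\bP$. Since $\beta$ is irrational, it also fixes all
contributions to $\inv(\bP)$ except those of the splits. A split contributes
$1$ if the earlier path goes east, and $0$ otherwise. At each split we may
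choose which path goes east, subject only to the paths ending in the prescribed
rows. Let $(x_i,y_i)$ and $(x_j,y_j)$ be the origins. By symmetry we may assume
that $y_i\le y_j$.

\smallskip
\noindent{\sc Case 1: $y_i=y_j$.} All choices are allowed, and each split gives
a factor $1+t$ on both sides. Hence $\Phi^+=\Phi^-$.

\smallskip
\noindent{\sc Case 2: $y_i<y_j$.} If the paths meet, then $P_i$ goes north at
the last split, and the choices at the other splits are free. Therefore
\[
\Phi^+=\Phi_0+\Phi_1,\qquad \Phi^-=\Phi_0+t\,\Phi_1,
\]
where $\Phi_0$ and $\Phi_1$ are the parts of $\Phi^+$ in which $P_i$ and $P_j$
are disjoint and in which they meet, respectively.

If $x_i\ge x_j$, then the paths must meet, so $\Phi^-=t\Phi^+$. If $x_i<x_j$,
exchange the parts of the two paths after the last split. This is a bijection
onto all families in which $P_i$ and $P_j$ have origins $(x_i,y_j)$ and
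$(x_j,y_i)$. By \eqref{moments}, it lowers $|\bP|$ by
$m=(x_j-x_i)(y_j-y_i)\ge1$. Thus $\Phi_1$ is $\tilde q^{\,m}$ times the series
$\Phi^-$ for the new origins. By induction, $\Phi_1\in\cA_n+q^N\TT[[q]]$.

\smallskip
In every case, \eqref{claim} holds for $\Phi^+$ if and only if it holds for
$\Phi^-$. This completes the induction.
\end{proof}

\section{Proof of Theorem~\ref{central}}\label{sec:6}

We take $n=\ell$ and the schedule $\beta=1$, $0<\xi_1<\dots<\xi_\ell<1$. So the
paths pass through the diagonals $x-y=T$ together, and on each diagonal they
move in the order of their indices. The residue of $1+a$ has order $\ell$ in
$\Z/s$. Hence two points on one diagonal have the same colour if and only if
their columns are congruent modulo $\ell$. If two paths are at such points, we
say that they \emph{collide} on that diagonal.

Fix an integer $b$. For $\by\in\mathcal Y$, let $\Phi_\by$ be the series $\Phi$
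with origins $(b+j,y_j)$, $j=1,\dots,\ell$, and put
\begin{equation}\label{Omega}
\Omega=\sum_{\by\in\mathcal Y}\sgn(\by)\;
t^{-\sum_{i<j}\lfloor(y_i-y_j)/\ell\rfloor}\;
\tilde q^{\,\frac12\sum_j(y_j-j)^2}\;\Phi_\by .
\end{equation}
By Lemma~\ref{span}, we have $\Omega\in\cA_\ell$.

Every family in \eqref{Omega} has only finitely many collisions, since both the
initial columns and the final rows are distinct modulo $\ell$. If two
consecutive diagonals carry no collision, then all residues modulo $\ell$ are
occupied on both. In that case all paths take the same step between them.

\begin{construction}[\sc The involution]\label{involution}
Let $\bP$ be a family with a collision. On the last diagonal that carries one,
choose the lexicographically smallest colliding pair $i<j$. Interchange the
directions of the steps with which $P_i$ and $P_j$ leave this diagonal, and keep
the directions of all other steps.
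\end{construction}

There is no collision on the next diagonal. So the two steps are different, and
no third path collides with $P_i$ and $P_j$ on the chosen diagonal. The
construction interchanges the residues of the columns of $P_i$ and $P_j$ on all
later diagonals. It creates no later collision and is therefore an involution.

\begin{lemma}\label{cancel}
Two families paired by Construction~\ref{involution} make opposite
contributions to \eqref{Omega}.
\end{lemma}

\begin{proof}
Suppose that in $\bP$ the path $P_i$ goes east and $P_j$ goes north. Then
$y_i\equiv y_j+1\pmod\ell$, and the construction replaces $(y_i,y_j)$ by
$(y_i-1,y_j+1)$. This reverses $\sgn(\by)$. It lowers
$\lfloor(y_i-y_j)/\ell\rfloor$ by one and leaves the other floors in
\eqref{Omega} unchanged.

On each diagonal, the multiset of colours and directions of the steps is
preserved. Hence $\overline D_\bP$ is unchanged, and $\inv(\bP)$ loses exactly
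the pair formed by the two modified steps. The total power of $t$ is thus
unchanged.

Finally, let $x_j(T)$ be the column of $P_j$ on the diagonal $x-y=T$. The
construction preserves $\sum_jx_j(T)$ for every $T$. Counting cells along
diagonals gives
\[
|\bP|=\sum_j\sum_T\bigl(x_j(T)-\max(b+j,\;y_j+T)\bigr).
\]
For large $T_0$, the sum of $\max(b+j,y_j+T)$ over $|T|\le T_0$ is
$(2T_0+1)(b+j)+\binom{T_0+y_j-b-j+1}2$. Since $\sum_jy_j$ is fixed, it follows
that $|\bP|+\frac12\sum_j(y_j-j)^2$ is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{central}]
By Lemma~\ref{cancel}, only the families without collisions remain in
\eqref{Omega}. In such a family all paths always take the same step. Hence
$y_j=j$, and the family consists of the boundary paths of a single partition
$\lambda$ placed at the origins $(b+j,j)$.

Translation by $(1,1)$ adds $1+a$ to the colour, and $1+a$ generates the
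subgroup $c\Z/s\Z$. So $\langle\overline D_\bP\rangle$ is a scalar multiple of
the word of $\lambda$ with origin of colour $b$, with each $u_g$ replaced by
$C_g$. For $\lambda=\emptyset$ it is a non-zero multiple of $C_b$. Dividing
$\Omega$ by a scalar gives the required series $\Omega_b$.

If $c=1$, then $\overline D_\bP=(1,\dots,1)$, and on every diagonal each colour
is occupied by exactly one path. Therefore $\inv(\bP)=s|\lambda|$ and
$\tilde q^{\,|\bP|}t^{\inv(\bP)}=Q^{|\lambda|}$. It follows that
$\Omega_0=C_0/(Q;Q)_\infty$.

For $v=1$ we have $\Phi_\by=\prod_jZ_{b+j+ay_j}$, and the above evaluation of
\eqref{Omega} is \eqref{det}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{centre}]
We identify $\cQ_{s,k}$ with its image under Theorem~\ref{main}. The series
$\Omega_b$ are central by Lemma~\ref{centralmon}. They are algebraically
independent, because their constant terms $C_b$ are.

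Let $f$ be central and homogeneous of degree $n$. After multiplying by a power
of $q$, we may assume that $f\in\cA_n$. The constant term of $f$ is a
polynomial in the $u_g$ that commutes with all $u_g$. By
Lemma~\ref{centralmon}, it is a polynomial in the $C_b$. Subtract from $f$ the
same polynomial in the $\Omega_b$ and divide by $q$. The result is again a
central element of $\cA_n$. Iterating, we express $f$ as a polynomial in the
$\Omega_b$ over $\FF[[q]]$. This proves the first assertion.

The meromorphic functions $\varkappa(m,n)$ of $(q,v)$ generate a countable field
$\KK_0$, which embeds into $\KK$ by expansion in $q$. Outside a countable union
of proper analytic subsets, evaluation at $(q,v)$ embeds $\KK_0$ into
$\mathbb C$. The algebra is defined over $\KK_0$. In each degree, the assertion
about its centre is a statement about ranks of matrices, so it is unaffected by
extension of the ground field. It therefore passes from $\KK$ to $\KK_0$, and
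from there to $\mathbb C$.
\end{proof}

\end{document}
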